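\documentclass[11pt]{article}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\hH}{\widehat H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
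\newcommand{\fu}{\mathfrak u}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\conv}{conv}

\title{Higher Filling Functions of Lie Groups\\ and Polycyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cornulier and Tessera characterized the connected Lie groups with
polynomially bounded Dehn function. We extend their characterization to
higher dimensions: for every connected Lie group and every virtually
polycyclic group we determine the first dimension in which there is no
polynomial isoperimetric inequality. Up to quasi-isometry such a group is a
simply connected solvable Lie group $G$. Let $\Phi_b$ be the set of weights
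of $G$ on the $b$-th homology of the Lie algebra of its exponential radical,
and let $\nu$ be the least value of $b+j$ over all relations
$\lambda+t_1\alpha_1+\dots+t_j\alpha_j=0$ with $b\ge1$, $\lambda\in\Phi_b$,
$\alpha_i\in\Phi_1$, and $t_i>0$. We prove that the integral filling
function $\FV^k_G$ is polynomially bounded for $2\le k<\nu$ and that
$\FV_G^\nu(v)$ grows at least like $\exp(v^c)$ for some $c>0$.
As an application we obtain a symmetric $n$-$(n+1)$-$(n+2)$ theorem for
polynomial fillings in fibre products of solvable Lie groups over nilpotent
quotients.
\end{abstract}

\section{Introduction}

A finitely generated group is of type $\FP_n$ when the cycles of dimension
less than $n$ in its Rips complexes can be filled after a bounded increase
of scale. The dimension in which this first fails can often be found from
the convex geometry of characters. A classical instance is \AA berg's
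theorem on metabelian groups of finite rank~\cite{Aberg}. Characters also
drive Kuckuck's recent proof~\cite{Kuckuck} that the finiteness lengths of
the two kernels add up in a fibre product over a virtually nilpotent
quotient, a symmetric form of the $n$-$(n+1)$-$(n+2)$ theorem of Cohen and
Shusterman~\cite{CS}.

In polycyclic groups and connected Lie groups every cycle can be filled,
and the corresponding question concerns the cost of doing so. The filling
function $\FV^k(v)$ is the volume needed to fill integral $(k-1)$-cycles of
volume at most $v$. Polynomial bounds on $\FV^2,\dots,\FV^n$ are a
quantitative form of type $\FP_n$; see Ji and Ramsey~\cite{JR} and Sauer and
Weis~\cite{SW} for this point of view. Such a bound fails already for the
three-dimensional group $\mathrm{SOL}$, whose Dehn function is
exponential~\cite{ECHLPT}. Gromov~\cite[Chapter~5]{Gromov} began the
systematic study of fillings in solvable Lie groups. After work of
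Dru\c tu~\cite{Drutu} and of Leuzinger and Pittet~\cite{LP}, the
two-dimensional problem was solved by Cornulier and Tessera~\cite{CT}, who
built on Abels' theory of compact presentability~\cite{Abels}. They showed
that the Dehn function of a connected Lie group is polynomially bounded
unless one of two obstructions occurs, one related to $\mathrm{SOL}$ and
one to second homology, and that it is exponential if either occurs.

In higher dimensions there are results for particular families. These
include nilpotent groups (Gromov, with a complete proof by
Pallier~\cite{Pallier}), the groups $\R^{m+1}\rtimes\R^m$ generalizing
$\mathrm{SOL}$ (Young~\cite{Young}), and horospheres in symmetric spaces
(Leuzinger and Young~\cite{LY}). To our knowledge, no criterion for general
Lie groups or polycyclic groups was available in any dimension above two.

\paragraph{Results.}
Let $G$ be a simply connected solvable Lie group with Lie algebra $\fg$.
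Its \emph{exponential radical} $\fu$ is the smallest ideal of $\fg$ such
that all operators $\ad Z$ have purely imaginary spectrum on $\fg/\fu$
(cf.\ \cite{Guivarch,Osin}). For $b\ge1$ let
$\Phi_b=\Phi_b(G)\subseteq\mathrm{Hom}(G,\R)$ be the finite set of
characters $\log|\mu|$, where $\mu\colon G\to\mathbb C^\times$ runs through
the composition factors of the $G$-module $H_b(\fu;\R)\otimes\mathbb C$.
A \emph{relation of length $b+j$} is an equation
\begin{equation}\label{eq:relation}
 \lambda+t_1\alpha_1+\dots+t_j\alpha_j=0
 \qquad(b\ge1,\ j\ge0,\ \lambda\in\Phi_b,\ \alpha_i\in\Phi_1,\ t_i>0).
\end{equation}
Let $\nu(G)\in\{2,3,\dots\}\cup\{\infty\}$ be the least length of a relation.

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected solvable Lie group and let $\nu=\nu(G)$.
Then the following hold:
\begin{enumerate}[(i)]
\item For every integer $k$ with $2\le k<\nu$ the function $\FV^k_G$ is
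polynomially bounded.
\item If $\nu<\infty$, then there are $c,C>0$ such that for all large $v$
\[
 \exp(v^c)\le\FV^\nu_G(v)\le\exp(Cv).
\]
\end{enumerate}
\end{theorem}

The relations of length two, with $(b,j)=(1,1)$ and $(b,j)=(2,0)$, are the
two obstructions of Cornulier and Tessera. Their obvious generalizations
are the relations with $b=1$ and those with $j=0$. These do not suffice:
already in dimension three there is a mixed obstruction, with
$(b,j)=(2,1)$; see Proposition~\ref{prop:mixed}.

Every connected Lie group and every virtually polycyclic group is
quasi-isometric to a group as in Theorem~\ref{thm:main}, so the theorem
applies to all of them.

\begin{corollary}\label{cor:gap}
Let $\Gamma$ be a connected Lie group or a virtually polycyclic group.
Then either all filling functions of $\Gamma$ are polynomially bounded, or
the first one that is not grows at least like $\exp(v^c)$ for some $c>0$.
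A virtually polycyclic group falls under the first alternative if and only
if it is virtually nilpotent.
\end{corollary}

Write $\ell(G)$ for the supremum of all $n\ge1$ such that $\FV_G^k$ is
polynomially bounded for $2\le k\le n$. Thus $\ell(G)=\nu(G)-1$. This
length obeys the formula that \cite{Kuckuck} gives for the finiteness
length.

\begin{theorem}[Symmetric $n$-$(n+1)$-$(n+2)$ theorem for polynomial
fillings]\label{thm:fibre}
For $i\in\{1,2\}$ let $1\to N_i\to G_i\to Q\to1$ be a short exact sequence
of simply connected solvable Lie groups, assume that $Q$ is nilpotent, and
let $P$ be the fibre product. Put $k_i=\ell(N_i)$ if $N_i$ and $G_i$ have the
same exponential radical, and $k_i=0$ otherwise. Then
\[
 \ell(P)\ge\min\{\ell(G_1),\ \ell(G_2),\ k_1+k_2+1\}.
\]
\end{theorem}

Our method gives no explicit degrees for the polynomial bounds. It also
leaves open the behaviour of $\FV^k_G$ for $k>\nu(G)$.

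\paragraph{Proof idea.}
We express polynomial filling as the vanishing of a homology theory $\hH_*$.
Like Novikov homology in~\cite{Kuckuck}, it is defined for auxiliary objects
that have no good finiteness properties themselves. In an ultrapower, the
numbers bounded by a polynomial in a fixed infinite integer form a valuation
ring. Consequently $G$ resembles a $p$-adic group, and it can be modelled by
a complex of cosets. Finite chains in this complex can be studied by
algebra, and $\hH_*$ is the derived functor of the operation that allows
sums with polynomially many terms. This formalism is patterned on the solid
abelian groups of Clausen and Scholze~\cite{Scholze}. It takes over the role
of ``Gromov's trick'' in~\cite{CT}.

The main algebraic step is a support theorem. It says that the $i$-th
homology of the coset complex is built from modules on which the exponential
radical acts through quotients whose weights span a space of dimension at
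most $i$. We prove it by cutting the complex into pieces over the rays of a
tree, in the spirit of~\cite{Aberg}, and choosing the rays generically.
Next we compute the coinvariants belonging to each such quotient. They
involve Lie algebra homology over $\Q$, which is enormous. After polynomial
sums are allowed, only Lie algebra homology over $\R$ remains, and this is
where the sets $\Phi_b$ enter. If there is no short relation, a Nakayama
lemma lowers the dimension of the support step by step, until the homology
vanishes. A shortest relation, on the other hand, gives a class that
survives even when subexponential sums are allowed.

\paragraph{Structure of the article.}
Section~\ref{sec:prelim} discusses weights and introduces $\hH_*$.
Section~\ref{sec:model} constructs the coset complex,
Section~\ref{sec:support} proves the support theorem, and
Section~\ref{sec:linear} computes the coinvariants. The two parts of
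Theorem~\ref{thm:main} are proved in Sections~\ref{sec:upper}
and~\ref{sec:lower}. Section~\ref{sec:consequences} contains the remaining
proofs and examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Filling functions and weights}

A \emph{model} of a group is a uniformly contractible simplicial complex $X$
of bounded degree that is quasi-isometric to it. For a simply connected
solvable Lie group one can take a triangulation of bounded geometry.
Let $\|\cdot\|$ be the $\ell^1$-norm on integral chains. For $k\ge2$ put
\[
 \FV^k(v)=\sup_{z}\ \min\{\|c\|\colon c\in C_k(X;\Z),\ \partial c=z\},
\]
where $z$ ranges over the $(k-1)$-cycles with $\|z\|\le v$. Up to the usual
equivalence of growth functions, this is independent of the model and agrees
with the Riemannian filling function for integral Lipschitz cycles; see
\cite[Chapter~10]{ECHLPT} and~\cite{ABDY}.

Let $G$ be a simply connected solvable Lie group, let $\fn=[\fg,\fg]$, and
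let $V=\fg/\fn$, so that $V^*$ is the space of continuous characters
$G\to\R$. Choose a Cartan subalgebra $\fh$. Then $\fn$ and $\fh$ are
nilpotent and $\fg=\fn+\fh$. Grouping the generalized eigenspaces of $\fh$
by the real parts of their eigenvalues gives a grading
$\fn=\bigoplus_{\alpha\in V^*}\fn_\alpha$. For some constant $C$ it satisfies
\begin{equation}\label{eq:ad}
 \bigl\|e^{-\alpha(Z)}e^{\ad Z}|_{\fn_\alpha}\bigr\|\le C(1+\|Z\|)^C
 \qquad(Z\in\fh).
\end{equation}
The exponential radical $\fu$ is the subalgebra generated by the
$\fn_\alpha$ with $\alpha\ne0$, and $\Phi_b$ is the set of weights of the
graded vector space $H_b(\fu)$. In particular $0\notin\Phi_1$, so that
$\nu=\nu(G)\ge2$.

Unless stated otherwise, a \emph{graded Lie algebra} is a finite-dimensional
nilpotent real Lie algebra graded by $V^*$. Its \emph{graded modules} are
assumed to be finite-dimensional and nilpotent. They are therefore iterated
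extensions of the trivial one-dimensional modules $\R(\lambda)$ of weight
$\lambda\in V^*$. A graded Lie algebra is \emph{tame} if some $v\in V$
satisfies $\alpha(v)>0$ for all its weights~$\alpha$.

\begin{lemma}\label{lem:weights}
Let $\fl$ be a graded ideal of $\fu$, let $\bar\fu=\fu/\fl$, let $\cC$ be the
closed convex cone generated by the weights of $\bar\fu$, let $d=\dim\cC$,
and let $b\ge1$. Then the following hold:
\begin{enumerate}[(i)]
\item If $d+1<\nu$, then $\bar\fu$ is tame.
\item If $\bar\fu$ is tame and $b+d<\nu$, then $H_b(\fl)$ has no weight in
$-\cC$.
\item If $\bar\fu$ is tame and $b+d\le\nu$, then $H_b(\fl)\to H_b(\fu)$ is
surjective in all weights in $-\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cone $\cC$ is generated by the weights of $H_1(\bar\fu)$, which lie in
$\Phi_1$. By Carath\'eodory's theorem,
\begin{equation}\label{eq:cara}
 \Phi_b\cap(-\cC)\ne\emptyset\quad\Longrightarrow\quad\nu\le b+d.
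\end{equation}
If $\bar\fu$ is not tame, then a convex combination of weights of
$H_1(\bar\fu)$ is zero, so $\Phi_1$ meets $-\cC$. This proves (i).

We prove (ii) and (iii) by induction on $b$. Assume $b+d\le\nu$ and consider
the spectral sequence
$E^2_{p,q}=H_p(\bar\fu;H_q(\fl))\Rightarrow H_{p+q}(\fu)$.
A weight of $E^2_{p,q}$ is the sum of a weight of $H_q(\fl)$ and $p$ weights
of $\bar\fu$. It does not lie in $-\cC$ if $1\le q<b$, by induction, or if
$q=0<p$, by tameness. Hence $H_b(\fl)_{\bar\fu}\to H_b(\fu)$ is an
isomorphism in all weights in $-\cC$, which gives (iii). By nilpotence, every
weight of $H_b(\fl)$ lies in $\mu+\cC$ for a weight $\mu$ of
$H_b(\fl)_{\bar\fu}$. Thus (ii) follows from~\eqref{eq:cara}.
\end{proof}

\subsection{Homology with polynomial sums}

Fix a non-principal ultrafilter on $\N$ and write ${}^*S$ for the ultrapower
of a set $S$. \emph{Internal} sets and maps are ultraproducts of sequences of
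sets and maps. Besides the transfer principle we use countable saturation:
\begin{itemize}
\item[(S)] An internal set that is covered by countably many internal sets
is covered by finitely many of them.
\end{itemize}
Fix an infinite $\omega\in{}^*\N$, called the \emph{scale}, and define convex
subrings $\FF\subset\PP\subset\EE$ of ${}^*\R$ by
\[
 \FF=\bigcup_{k\in\N}[-k,k],\qquad
 \PP=\bigcup_{k\in\N}[-\omega^k,\omega^k],\qquad
 \EE=\bigcup_{k\in\N}\bigl[-e^{\omega^k},e^{\omega^k}\bigr].
\]
The ring $\EE$ is local, with maximal ideal
$\ft=\bigcap_{k\in\N}[-e^{-\omega^k},e^{-\omega^k}]$. For a real vector
space $Y$ we write $Y_\EE=Y\otimes_\R\EE$, and similarly for other
coefficients.

A set is \emph{$\sigma$-internal} if it is a countable union of internal
sets. A \emph{definable set} is the quotient of a $\sigma$-internal set by a
$\sigma$-internal equivalence relation. A map is \emph{definable} if the
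preimage of its graph is $\sigma$-internal. By (S), a definable map between
$\sigma$-internal sets is internal on each internal subset. Making internal
choices on countably many pieces gives:
\begin{itemize}
\item[(C)] A definable surjection of $\sigma$-internal sets has a definable
section.
\end{itemize}
Definable abelian groups and definable homomorphisms form an abelian
category, in which exactness means exactness of the underlying groups. A
group with $\sigma$-internal sets of generators and relations is definable.
This covers tensor products, induced modules, countable colimits, and direct
sums of definable families. All of these have their ordinary meaning, in
terms of finite sums. For $\sigma$-internal $S$ the group $\Z[S]$ is
projective, by (C). We call such groups \emph{free}. Every definable abelian
group is a quotient of a free one.

Let $\Z\langle S\rangle$ be the $\sigma$-internal group of all internal
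${}^*\Z$-linear combinations of elements of $S$ whose $\ell^1$-norm lies in
$\PP$. Under a definable homomorphism $\Z[S]\to\Z[T]$, the images of the
elements of an internal subset of $S$ have uniformly bounded norm, by (S).
So the homomorphism extends by internal linearity to
$\Z\langle S\rangle\to\Z\langle T\rangle$. This defines an additive functor
on free groups.

\begin{definition}
Let $C$ be a definable chain complex (always in non-negative degrees).
Choose a free resolution $\Z[S_*]\to C$ and put
$\hH_i(C)=H_i(\Z\langle S_*\rangle)$. A group is regarded as a complex in
degree $0$. We call $C$ \emph{negligible} if $\hH_*(C)=0$, and we call a chain
map an \emph{equivalence} if it induces an isomorphism on $\hH_*$.
\end{definition}

These are ordinary hyper-derived functors. Thus short exact sequences give
long exact sequences, and a complex with negligible terms is negligible.
If $H_i(C)=0$ for all $i\le m$, then $\hH_i(C)=0$ for all $i\le m$.

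A \emph{polynomial sum} is the sum of an internal family $z_1,\dots,z_m$ in
$\Z\langle S\rangle$ with $m\in\PP$. By (S) it lies in $\Z\langle S\rangle$.
By (C), an internal family of boundaries in $\Z\langle S_*\rangle$ has an
internal family of fillings. Hence
\begin{equation}\label{eq:closed}
 \text{a polynomial sum of boundaries is a boundary.}
\end{equation}

\begin{lemma}\label{lem:formal}
The following hold:
\begin{enumerate}[(i)]
\item $\hH_*$ commutes with colimits of sequences.
\item If $\hH_i(C)=0$ and $S$ is $\sigma$-internal, then
$\hH_i(\Z[S]\otimes C)=0$.
\item Let $M$ be a negligible group. Then $M'\otimes M$ is negligible for
every definable $M'$ such that $M$ or $M'$ is torsion-free. If $A\le B$ are
$\sigma$-internal groups and $A$ acts definably on $M$, then $\Ind_A^BM$ is
negligible.
\item Let $m\in\PP\cap{}^*\N$ and let $f_k\colon C\to C'$, $0\le k\le m$, be a
definable family of chain maps, with a definable family of homotopies from
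$f_k$ to $f_{k+1}$. Then $f_0$ and $f_m$ induce the same map on $\hH_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (S), $\hH_*$ commutes with countable direct sums, and the telescope
sequence gives (i). Let $\Z[T_*]\to C$ be a free resolution. A cycle in
$\Z\langle S\times T_i\rangle$ is an internal family of polynomially many
cycles in $\Z\langle T_i\rangle$. Filling them by (C) gives (ii). For (iii),
apply (ii) to a free resolution of $M'$, or to the bar resolution of
$\Ind_A^BM$, whose terms are $\Z[B\times A^s]\otimes M$.

For (iv), let $I$ be the complex of finite chains on the path with vertices
$0,\dots,m$. The data form a chain map $I\otimes C\to C'$. The two end
inclusions $\Z[T_*]\to I\otimes\Z[T_*]$ become homotopic after applying
$\Z\langle-\rangle$, by the homotopy $c\mapsto\sum_{k<m}[k,k+1]\otimes c$.
\end{proof}

Part (iv) has content even if $f_k=f_{k+1}$ for all $k$. Equality in a
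definable group is not an internal condition, so $f_0$ and $f_m$ can still
differ. The next lemma exploits this. We write $\widetilde\Z[S]$ for the
kernel of the augmentation $\Z[S]\to\Z$.

\begin{lemma}\label{lem:negligible}
Let $s\ge1$. Then the following hold:
\begin{enumerate}[(i)]
\item The groups $\PP/\FF$ and $\widetilde\Z[(\PP/\FF)^s]$ are negligible.
\item With tensor products over $\Q$, multiplication
$\EE^{\otimes s}/\PP^{\otimes s}\to\EE/\PP$ is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma~\ref{lem:formal}(i) we may replace $\PP$ by $m\FF$, where $m$ is
a power of $\omega$. On either group let $f_k$ be induced by multiplication
by $1-k/m$. Then $f_k=f_{k+1}$, $f_0=\mathrm{id}$, and $f_m=0$. Now apply
Lemma~\ref{lem:formal}(iv).

(ii) Put $M=\EE/\PP$ and $\mathcal Z=\PP\cap{}^*\Z$. Let $B$ be $\EE$ or
$\PP/\mathcal Z={}^*\R/{}^*\Z$. For $0\le k\in\mathcal Z$ the endomorphism
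$f_k=2^k\otimes2^{-k}$ of $B\otimes M$ is defined, and $f_k=f_{k+1}$. So every
$f_k$ induces the identity on $\hH_*$. The colimit of $B\otimes M$ along
$f_\omega,f_{\omega^2},\dots$ is zero. Hence $B\otimes M$ is negligible.

Since $\mathcal Z/\Z\cong\PP/\FF$ is negligible as well, so is
$(\PP/\Z)\otimes M$. Therefore $M\to\PP\otimes M$ is an equivalence, and so is
its left inverse, multiplication. By Lemma~\ref{lem:formal}(iii) and induction,
$\PP^{\otimes(s-1)}\otimes M\to M$ is an equivalence. Its source is a
subgroup of $\EE^{\otimes s}/\PP^{\otimes s}$. The quotient has a finite
filtration with factors $\PP^{\otimes i}\otimes M\otimes\EE^{\otimes j}$,
$j\ge1$, and these are negligible.
\end{proof}

\section{The coset complex}\label{sec:model}

An \emph{$a$-simplex} is a tuple $\sigma=(x_0,\dots,x_a)$ in $V_\PP$. It is
\emph{small} if its diameter lies in $\FF$. A \emph{coefficient system} $\cE$
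is a definable family of abelian groups $\cE(\sigma)$, with a definable,
functorial family of homomorphisms $\cE(\sigma)\to\cE(\tau)$ for
$\tau\subseteq\conv\sigma$. Convex hulls are taken over ${}^*\R$. Put
\[
 C_a(\cE)=\bigoplus_{\sigma\in V_\PP^{a+1}}\cE(\sigma),
\]
with the usual alternating boundary. We write $H_*(\cE)$ and $\hH_*(\cE)$ for
the two homologies of $C(\cE)$. For a complex of coefficient systems we use
the total complex. Let $C^{\mathrm{sm}}(\cE)$ be the subcomplex on the small
simplices.

\begin{lemma}\label{lem:small}
The inclusion $C^{\mathrm{sm}}(\cE)\to C(\cE)$ is an equivalence.
\end{lemma}
\begin{proof}
First let $\cE(\tau)=\Z[\{s\in S\colon\tau\subseteq\conv\sigma_s\}]$ for a
definable family of simplices $\sigma_s$ indexed by a $\sigma$-internal set
$S$. By Lemma~\ref{lem:formal}(i) we may assume that $S$ is internal, so that
all $\sigma_s$ have diameter at most some $m\in\PP\cap{}^*\N$. In the summand
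indexed by $s$, apply the homothety of ratio $1-k/m$ about the first vertex of
$\sigma_s$. The prism homotopies between consecutive homotheties preserve
$C^{\mathrm{sm}}(\cE)$. By Lemma~\ref{lem:formal}(iv), the augmentations of
both complexes to $\Z[S]$ are equivalences.

A general system $\cE$ is a quotient of one of this form: take for $S$ the
representatives of the pairs $(\sigma,e)$ with $e\in\cE(\sigma)$. If $\cE'$ is
the kernel, then
$\hH_i(C(\cE)/C^{\mathrm{sm}}(\cE))\cong
\hH_{i-1}(C(\cE')/C^{\mathrm{sm}}(\cE'))$. Induction on $i$ finishes the proof.
\end{proof}

For $\alpha\in V^*$ and a graded real vector space $Y$ put
\[
 \PP_{\alpha,\sigma}=e^{\min_i\alpha(x_i)}\,\PP,\qquad
 Y_\sigma=\bigoplus_\alpha Y_\alpha\otimes_\R\PP_{\alpha,\sigma}\subseteq Y_\EE.
\]
Then $\ft\subseteq\PP_{\alpha,\sigma}$ and
$\PP_{\alpha,\sigma}\PP_{\beta,\sigma}\subseteq\PP_{\alpha+\beta,\sigma}$.
If $\sigma$ is small, then $\PP_{\alpha,\sigma}=e^{\alpha(x_0)}\PP$.
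For any graded Lie algebra $\fu$, the Baker--Campbell--Hausdorff formula
defines a nilpotent group $U=\exp\fu_\EE$ with subgroups
$U_\sigma=\exp\fu_\sigma$. For a graded $\fu$-module $Y$ we obtain coefficient
systems of $U$-modules
\[
 \cF(\sigma)=\Z[U/U_\sigma],\qquad
 \cG(\sigma)=\widetilde\Z[U/U_\sigma],\qquad
 \cF_Y(\sigma)=\Ind_{U_\sigma}^U(Y_\EE/Y_\sigma).
\]
The functor $Y\mapsto\cF_Y$ is exact. If the action is ignored, then
$\cF=\cG\oplus\Z$. The normal subgroup $\exp\fu_\ft$ acts trivially on $\cF$.
Objects attached to a quotient $\bar\fu$ are marked with a bar.

\begin{proposition}\label{prop:model}
Let $G$ be a simply connected solvable Lie group with exponential radical
$\fu$, let $X$ be a model of $G$, let $o$ be a vertex of ${}^*X$, and let $X_a$
be the set of $a$-simplices of ${}^*X$ whose distance from $o$ lies in $\PP$.
Then for all $m\ge1$
\[
 H_m(\Z\langle X_*\rangle)\cong\hH_m(\cG).
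\]
\end{proposition}
\begin{proof}
Let $G_\FF\le G_\PP\le{}^*G$ consist of the elements whose distance from $1$
lies in $\FF$ and in $\PP$, respectively. By uniform contractibility and
bounded degree, $\Z[X_*]$ has no homology in positive degrees. Its $H_0$ is
free abelian on the classes of vertices at finite distance from each other. A
quasi-isometry followed by a translation identifies these classes with
$G_\PP/G_\FF$. Hence
$H_*(\Z\langle X_*\rangle)=\hH_*(\Z[G_\PP/G_\FF])$.

We claim that
\begin{equation}\label{eq:GP}
 G_\PP=U\cdot\exp\fn_\PP\cdot\exp\fh_\PP .
\end{equation}
The last two factors clearly lie in $G_\PP$. The group $U$ is generated by the
elements of $\exp(\fn_\alpha)_\EE$, $\alpha\ne0$. By \eqref{eq:ad}, each of
them is conjugate under $\exp\fh_\PP$ to an element of $\exp\fn_\PP$.
Conversely, an element of $G_\PP$ is an internal product
$n_1h_1\cdots n_rh_r$ with $r\in\PP$ and with $n_i$ and $h_i$ in the unit balls
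of ${}^*\exp\fn$ and ${}^*\exp\fh$. Move the $h_i$ to the right. In a nilpotent
Lie group, the logarithm of a product of $r$ elements is bounded by a
polynomial in $r$ and the largest norm of their logarithms. So all
$h_1\cdots h_i$ lie in $\exp\fh_\PP$. By \eqref{eq:ad}, the conjugated $n_i$
lie in $\exp\fn_\EE$ and map into $\exp(\fn/\fu)_\PP$, because $\fn/\fu$ has
weight zero. The same is then true of their product. This proves
\eqref{eq:GP}.

Let $\fn=\fn^1\supseteq\fn^2\supseteq\cdots$ be the lower central series, and
put $G^i=\exp(\fn^i_\PP)\,G_\FF$. These subgroups descend to $G_\FF$ in
finitely many steps, and each coset space $G^i/G^{i+1}$ is in definable
bijection with some $(\PP/\FF)^s$. The kernel of
$\Z[G_\PP/G^{i+1}]\to\Z[G_\PP/G^i]$ is induced from
$\widetilde\Z[G^i/G^{i+1}]$. By Lemmas~\ref{lem:formal}(iii)
and~\ref{lem:negligible}(i), the map $\Z[G_\PP/G_\FF]\to\Z[G_\PP/G^1]$ is
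therefore an equivalence.

Choose a linear section $V\to\fh$, and let $a(x)$ be the exponential of the
image of $x$. By \eqref{eq:GP}, every coset of $G^1$ has the form $ua(x)G^1$
with $u\in U$ and $x\in V_\PP$. By \eqref{eq:ad},
$U\cap a(x)G^1a(x)^{-1}=U_x$. Hence $ua(x)G^1=u'a(x')G^1$ if and only if
$x-x'\in V_\FF$ and $uU_x=u'U_x$. On the other hand, $\cF$ is constant on the
simplices in each coset of $V_\FF$, and these simplices form an acyclic
complex. So $C^{\mathrm{sm}}(\cF)$ is a resolution of $\Z[G_\PP/G^1]$. We
conclude by Lemma~\ref{lem:small}, since $\hH_m(\cF)=\hH_m(\cG)$ for $m\ge1$.
\end{proof}

\section{The support theorem}\label{sec:support}

In this section $\fu$ is an arbitrary graded Lie algebra. For a subspace
$W\subseteq V^*$ let $\fl_W$ be the ideal generated by the $\fu_\alpha$ with
$\alpha\notin W$, and let $L_W=\exp(\fl_W)_\EE$. Only finitely many subgroups
arise in this way. If $\bar\fu$ is a graded quotient, then $L_W$ maps onto
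$\bar L_W$. For a normal subgroup $L$ of $U$ let
$I_L=\ker(\Z U\to\Z[U/L])$, and write $I_W$ for $I_{L_W}$.

\begin{definition}
A module is \emph{supported on} a family of normal subgroups if each of its
non-zero subquotients contains a non-zero vector fixed by a member of the
family. For a $U$-module $M$ we write $\dim M\le d$ if $M$ is supported on
$\{L_W\colon\dim W\le d\}$. In particular $\dim M\le-1$ means that $M=0$.
\end{definition}

The modules supported on a given family are closed under subquotients,
extensions, and direct limits. Indeed, a non-zero subquotient of an extension
or a direct limit has a non-zero submodule that is a subquotient of one of the
given modules. Let $J_d$ be the product, in some order, of the finitely many
ideals $I_W^2$ with $\dim W\le d$. In particular $J_{-1}=\Z U$.

\begin{lemma}\label{lem:transfer}
Let $d\ge-1$. Then the following hold:
\begin{enumerate}[(i)]
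\item One has $\dim M\le d$ if and only if for every $z\in M$ and every
sequence $\xi_1,\xi_2,\dots$ in $J_d$ there is a $k$ with
$\xi_k\cdots\xi_1z=0$.
\item If $C$ is a definable complex of $U$-modules with $\dim H_i(C)\le d$ for
all $i\le m$, then $\dim\hH_m(C)\le d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The vectors $z$ with the stated property form a submodule $M_0$. If
$\dim M\le d$ and $M_0\ne M$, then some $z\notin M_0$ satisfies
$J_dz\subseteq M_0$, which is absurd. Conversely, the property passes to
subquotients. It forces a non-zero module to contain a non-zero vector killed
by $J_d$, and hence a non-zero vector killed by one of the factors $I_W$.

(ii) For every sequence in $J_d$, the colimit of
$C\xrightarrow{\xi_1}C\xrightarrow{\xi_2}\cdots$ has no homology in degrees
$\le m$. So its $\hH_m$ vanishes. Apply Lemma~\ref{lem:formal}(i) and part (i).
\end{proof}

The rest of this section concerns ordinary homology, and definability plays no
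role. The induction requires a relative version of our complexes. For
$\beta\in V^*$ and $y\in\EE$ consider the convex set
\[
 D(\beta,y)=\{x\in V_\PP\colon y\in e^{\beta(x)}\PP\}.
\]
A simplex $\sigma$ lies in it exactly when $y\in\PP_{\beta,\sigma}$. Let $\cD$
be a finite list of pairs $(\beta_k,y_k)$, and let $B(\cD)$ be the span of the
$\beta_k$. Let $C(\cE,\cD)$ be the quotient of $C(\cE)$ by the summands whose
simplex lies in some $D(\beta_k,y_k)$. Its homology is denoted by
$H_*(\cE,\cD)$.

\begin{lemma}\label{lem:flow}
The following hold:
\begin{enumerate}[(i)]
\item $H_i(\Z,\cD)=0$ for $i<\dim B(\cD)$.
\item If some $v\in V$ is annihilated by $B(\cD)$ and satisfies $\alpha(v)>0$
for all weights $\alpha$ of $\fu$, then $H_*(\cF,\cD)\to H_*(\Z,\cD)$ is an
isomorphism.
\item If some $v\in V$ satisfies $\lambda(v)>0$ and $\alpha(v)\ge0$ for all
weights $\alpha$ of $\fu$, then $H_*(\cF_{\R(\lambda)})=0$.
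\end{enumerate}
\end{lemma}
\begin{proof}
(i) The simplices in a non-empty subset of $V_\PP$ form an acyclic complex. So
$H_i(\Z,\cD)$ is the reduced $(i-1)$-st homology of the nerve of the sets
$D(\beta_k,y_k)$. If some $y_k$ lies in $\ft$, then the complex is zero.
Otherwise $\log|y_k|\in\PP$, and for large $r\in\N$ the nerve is that of the
internal sets $\{\beta_k\ge\log|y_k|-r\log\omega\}\subseteq{}^*V$. Here we use
that a solvable system of such inequalities has a solution whose coordinates
are real linear combinations of the right-hand sides. By transfer, this is the
nerve of some sets $\{\beta_k\ge c_k\}\subseteq V$ with $c_k\in\R$. Their union
is the complement of an open convex polyhedron, which is empty or has
lineality space $B(\cD)^\perp$. Such a complement is contractible or homotopy
equivalent to a sphere of dimension $\dim B(\cD)-1$.

(ii), (iii) For $0\le r\in\PP$, translation by $rv$ and the natural projections
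of coefficients define a chain endomorphism of $C(\cG,\cD)$ in case (ii) and
of $C(\cF_{\R(\lambda)})$ in case (iii). The prism operator is a homotopy from
it to the identity, because none of the forms involved decreases along $v$.
Any given chain is sent to zero when $r$ is large enough.
\end{proof}

\begin{theorem}[Support theorem]\label{thm:support}
Let $\fu$ be a graded Lie algebra, let $\cD$ be a finite list as above, and let
$i\ge0$. Then $H_i(\cF,\cD)$ is supported on the subgroups $L_W$ with
$W\supseteq B(\cD)$ and $\dim W\le i$.
\end{theorem}
\begin{proof}
We use induction on $\dim\fu$, for all lists at once. The case $\fu=0$ is
Lemma~\ref{lem:flow}(i). Since $\exp\fu_\ft$ acts trivially, we may work over
the field $\Bbbk=\EE/\ft$ and replace $U$ by $\exp\fu_\Bbbk$. Put $B=B(\cD)$ and
call $W$ \emph{admissible} if $W\supseteq B$ and $\dim W\le i$.

Let $M$ be a non-zero subquotient of $H_i(\cF,\cD)$. Among the graded ideals of
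$\fu$ whose group fixes a non-zero vector of $M$, choose a maximal one, $\fl$.
Replace $M$ by the submodule of vectors fixed by $\exp\fl_\Bbbk$.

\smallskip\noindent
\emph{Claim. If $\fu'$ is a graded ideal of codimension one, then the weights of
the image of $\fu'$ in $\fu/\fl$ lie in an admissible subspace.}
\smallskip

Objects attached to $\fu'$ are marked with a prime. Choose
$e\in\fu\setminus\fu'$ homogeneous, of weight $\alpha$, and put
$g_t=\exp(te)$ for $t\in\Bbbk$. Let $T\subseteq\Bbbk$ be any cofinite subset.
The image $\PP_{\alpha,\sigma}/\ft$ of $U_\sigma$ in $U/U'=\Bbbk$ is infinite.
So every coset $uU_\sigma$ meets $g_tU'$ for some $t\in T$.

For $t_1,\dots,t_s\in T$, the cosets meeting $g_{t_1}U'\cup\dots\cup g_{t_s}U'$
span a $U'$-invariant subcomplex of $C(\cF,\cD)$. These subcomplexes form a
directed family whose union is the whole complex. The cosets meeting
$g_{t_s}U'$ form a copy of $U'/U'_\sigma$, and they meet $g_{t_k}U'$ exactly
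when $t_s-t_k\in\PP_{\alpha,\sigma}$. Hence the quotient of the subcomplex for
$t_1,\dots,t_s$ by the one for $t_1,\dots,t_{s-1}$ is
\[
 C\bigl(\cF',\ \cD\cup\{(\alpha,t_s-t_k)\colon k<s\}\bigr),
\]
with the $U'$-action conjugated by $g_{t_s}$. By the induction hypothesis,
\begin{equation}\label{eq:generic}
 \text{the $U'$-module $M$ is supported on }
 \{g_tL'_Wg_t^{-1}\colon t\in T,\ W\text{ admissible}\}.
\end{equation}

Among all $\Bbbk$-ideals of $\fu'_\Bbbk$ whose group fixes a non-zero vector of
$M$, choose a maximal one, $\mathfrak d$. Apply \eqref{eq:generic} to the
$U'$-submodule fixed by $\exp\mathfrak d$. By maximality,
\begin{equation}\label{eq:contained}
 e^{t\ad e}\,\fl'_W\subseteq\mathfrak d
\end{equation}
for some $t\in T$ and some admissible $W$. This holds for every cofinite $T$,
and there are only finitely many ideals $\fl'_W$. So for some admissible $W$
the inclusion \eqref{eq:contained} holds for infinitely many $t$. As
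$e^{t\ad e}$ is polynomial in $t$, it follows that $\mathfrak d$ contains
$\sum_k(\ad e)^k\fl'_W$. This sum is a graded ideal of $\fu$ whose group fixes
a non-zero vector of $M$. By maximality of $\fl$ it lies in $\fl$. In
particular $\fl'_W\subseteq\fl$, which proves the claim.

\smallskip
Let $W_0$ be spanned by $B$ and the weights of $\fu/\fl$. Then $L_{W_0}$ fixes
$M$, so it suffices to show that $\dim W_0\le i$. Suppose not. Choose a
homogeneous basis $e_1,\dots,e_s$ of a complement of $[\fu,\fu]$, with weights
$\alpha_1,\dots,\alpha_s$. Apply the claim to the ideal spanned by $[\fu,\fu]$
and the $e_l$ with $l\ne k$, and let $W_k$ be the resulting admissible
subspace. Since $W_0\not\subseteq W_k$, we have $e_k\notin\fl$ and
$\alpha_k\notin W_k$. As no $e_l$ lies in $\fl$, we also have $\alpha_l\in W_k$
for $l\ne k$. So $\alpha_1,\dots,\alpha_s$ are linearly independent modulo $B$,
and there is a $v\in B^\perp$ with $\alpha_k(v)=1$ for all $k$.

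By Lemma~\ref{lem:flow}(ii), $M$ is then a subquotient of the trivial module
$H_i(\Z,\cD)$. Hence $\fl=\fu$ and $W_0=B$. But $\dim B\le i$ by
Lemma~\ref{lem:flow}(i), a contradiction.
\end{proof}

\begin{corollary}\label{cor:support}
Let $Y$ be a graded $\fu$-module, let $\cC$ be the closed convex cone generated
by the weights of $\fu$, and let $a\ge0$. Then $\dim H_a(\cG)\le a$ and
$\dim H_a(\cF_Y)\le a$. If $Y$ has no weight in $-\cC$, then $H_*(\cF_Y)=0$.
\end{corollary}
\begin{proof}
The module $H_a(\cG)$ embeds in $H_a(\cF)$, so the first assertion is
Theorem~\ref{thm:support} for the empty list. For the others we may assume
that $Y=\R(\lambda)$, so that
$\cF_Y(\sigma)=\cF(\sigma)\otimes\EE/\PP_{\lambda,\sigma}$. If
$\lambda\notin-\cC$, then a separating hyperplane provides a vector as in
Lemma~\ref{lem:flow}(iii).

In general, let $A\subseteq\EE$ be a finite-dimensional $\Q$-subspace. The
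subspaces $A\cap\PP_{\lambda,\sigma}$ form a chain, so $A$ has a basis $(y_k)$
adapted to all of them. The subcomplex of $C(\cF_Y)$ given by $A$ is then
$\bigoplus_kC(\cF,\{(\lambda,y_k)\})\otimes\Q$. Apply
Theorem~\ref{thm:support} and pass to the direct limit over $A$.
\end{proof}

\section{Coinvariants and Lie algebra homology}\label{sec:linear}

For a group $A$ let $EA$ be the simplicial set of tuples in $A$. We write
$\cU$ for the enveloping algebra and $\widehat\cU$ for its completion at the
augmentation ideal. We need the following classical comparison.

\begin{theorem}[Nomizu~\cite{Nomizu}; see also
{\cite[Section~5]{SuslinWodzicki}}]\label{thm:nomizu}
Let $\fk$ be a finite-dimensional nilpotent Lie algebra over $\Q$ and let
$A=\exp\fk$. Then there is an $A$-equivariant, augmentation-preserving chain
map from $C(EA)$ to the completed Koszul complex
$\widehat\cU(\fk)\otimes\Lambda\fk$. It is natural in $\fk$ and induces
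isomorphisms $H_b(A;\Z)\cong H_b(\fk;\Q)$ for $b\ge1$.
\end{theorem}

The target is dual to the complex of polynomial differential forms on $A$. The
map integrates these over the simplices obtained by iterated coning along left
translates of one-parameter subgroups. Nomizu's theorem, applied to the
lattices that exhaust $A$, gives the isomorphism with rational coefficients.
The groups $H_b(A;\Z)$, $b\ge1$, are already $\Q$-vector spaces~\cite{HMR}.

Let $\fu$ be a graded Lie algebra, let $\fl$ be a graded ideal such that
$\bar\fu=\fu/\fl$ is tame, let $L=\exp\fl_\EE$, and fix $n\ge1$. Choose
$v\in V$ on which all weights of $\bar\fu$ are positive. Choose $c\ge0$ such
that $\mu(v)\le c$ whenever $\mu$ is a sum of at most $n+1$ weights of $\fu$.
Consider the Chevalley--Eilenberg complex $\cU(\bar\fu)\otimes\Lambda\fu$ of
$\fu$ with coefficients in $\cU(\bar\fu)$. Take the kernel of its augmentation,
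and divide by all weight spaces of weight $\mu$ with $\mu(v)>c$. The result is
a finite-dimensional complex $K$ of graded $\bar\fu$-modules. By Shapiro's
lemma,
\begin{equation}\label{eq:K}
 H_0(K)=0\qquad\text{and}\qquad H_b(K)=H_b(\fl)\quad(1\le b\le n+1).
\end{equation}
For a complex $C$ of $U$-modules put $C_{hL}=(C(EU)\otimes C)_L$. This is a
complex of $\bar U$-modules.

\begin{proposition}\label{prop:linear}
For every $m<n$ there is an isomorphism of $\bar U$-modules
\[
 \hH_m(C(\cG)_{hL})\cong\hH_{m+1}(\bar\cF_K).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: group homology.} By Lemma~\ref{lem:flow}(ii), the map
$C(\bar\cF)\to C(\Z)$ is a quasi-isomorphism. So $C(\cG)$, shifted up by one
degree, is quasi-isomorphic to the cone of $C(\cF)\to C(\bar\cF)$. Put
$B=C(EU)_L$ and $B_\sigma=C(EU_\sigma)_{L_\sigma}\subseteq B$. Then
$\bar\cF(\sigma)_{hL}=\Ind_{\bar U_\sigma}^{\bar U}B$. The inclusion
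$EU_\sigma\subseteq EU$ gives a quasi-isomorphism
\[
 \Ind_{\bar U_\sigma}^{\bar U}B_\sigma
 =\Z\bar U\otimes_{U_\sigma}C(EU_\sigma)
 \longrightarrow\Z\bar U\otimes_{U_\sigma}C(EU)=\cF(\sigma)_{hL}.
\]
Hence $\hH_m(C(\cG)_{hL})$ is $\hH_{m+1}$ of the complex of coefficient systems
$\sigma\mapsto\Ind_{\bar U_\sigma}^{\bar U}(B/B_\sigma)$.

\emph{Step 2: Lie algebra homology over $\Q$.} Regard $\fu_\EE$ and $\fu_\sigma$
as $V^*$-graded Lie algebras over $\Q$, with ideals $\fl_\EE$ and $\fl_\sigma$.
Repeat the construction of $K$ for them, taking enveloping algebras, exterior
powers, and tensor products over $\Q$. This gives complexes
$K^\Q\supseteq K^\Q_\sigma$. Each simplex of $EU$ lies in the group of a
finite-dimensional $\Q$-subalgebra. So Theorem~\ref{thm:nomizu} gives
$\bar U_\sigma$-equivariant chain maps
\begin{equation}\label{eq:vanest}
 B/B_\sigma\longrightarrow K^\Q/K^\Q_\sigma,
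\end{equation}
compatible as $\sigma$ varies. They are definable. Indeed, by naturality they
are given in each degree by a universal series, computed in a free nilpotent
Lie algebra, and only finitely many of its terms survive the truncation.

For $1\le b\le n+1$ we have $H_b(B)=H_b(L;\Z)$ and
$H_b(K^\Q)=H_b(\fl_\EE;\Q)$, where $\fl_\EE$ is regarded over $\Q$. The induced
map between these is an isomorphism, by Theorem~\ref{thm:nomizu}, naturality,
and passage to direct limits. The same holds for $B_\sigma$ and $K^\Q_\sigma$.
By the five lemma, \eqref{eq:vanest} is an isomorphism on homology in degrees
$\le n+1$. After inducing to $\bar U$ and forming total complexes, it therefore
gives an isomorphism on $\hH_i$ for $i\le n$.

\emph{Step 3: Lie algebra homology over $\R$.} Multiplication of scalars gives
$\bar U_\sigma$-equivariant surjections of complexes
\begin{equation}\label{eq:mult}
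 K^\Q/K^\Q_\sigma\longrightarrow K_\EE/K_\sigma .
\end{equation}
Fix a degree, and let $M_\sigma$ be the kernel in that degree. By the
Poincar\'e--Birkhoff--Witt symmetrization, the corresponding term of $K^\Q$ is
a finite direct sum of tensor products of symmetric and exterior powers of
weight spaces of $\bar\fu_\EE$ and $\fu_\EE$. Each product has at least one
factor. Over $\Q$, symmetric and exterior powers are natural direct summands
of tensor powers.

Suppose that $\sigma$ is small. Choose real bases of the weight spaces, and
rescale those of weight $\alpha$ by $e^{\alpha(x_0)}$. In the given degree,
this identifies \eqref{eq:mult} with a direct summand, independent of
$\sigma$, of a finite sum of maps
$\EE^{\otimes s}/\PP^{\otimes s}\to\EE/\PP$ with $s\ge1$. By
Lemma~\ref{lem:negligible}(ii), $M_\sigma$ is isomorphic to a fixed negligible
group $M$, definably in $\sigma$.

The sum of the groups $\Ind_{\bar U_\sigma}^{\bar U}M_\sigma$ over all small
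$a$-simplices therefore has a bar resolution whose terms have the form
$\Z[S]\otimes M$. So it is negligible, by Lemma~\ref{lem:formal}(ii). Thus
\eqref{eq:mult} induces an equivalence of the total complexes on small
simplices. Lemma~\ref{lem:small} completes the proof.
\end{proof}

\section{Polynomial upper bounds}\label{sec:upper}

From now on $\fu$ is the exponential radical of $G$. Fix $m\ge0$ and put
$M=\hH_m(\cG)$. We compute $M$ from an equivariant resolution
$R_*=\Z[U\times S_*]$ of $C(\cG)$, so that $U$ acts definably on the cycles in
$\Z\langle U\times S_m\rangle$.

Call a subgroup $M'\le M$ \emph{closed} if every polynomial sum of cycles with
classes in $M'$ has its class in $M'$. We write $\overline{M'}$ for the
smallest closed subgroup containing a subgroup $M'$. The zero subgroup is
closed by \eqref{eq:closed}. The preimage of a closed subgroup under an element
of $\Z U$ is closed. Hence closures of submodules are submodules, and
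$I\,\overline{M'}\subseteq\overline{IM'}$ for every ideal $I$ of $\Z U$.

\begin{lemma}\label{lem:hurewicz}
Let $\fl$ be a graded ideal, let $L=\exp\fl_\EE$, and assume that
$\hH_i(\cG)=0$ for all $i<m$. Then the natural $U$-equivariant map
$M\to\hH_m(C(\cG)_{hL})$ is surjective, and its kernel is contained in
$\overline{I_LM}$.
\end{lemma}
\begin{proof}
The complex $C(\cG)_{hL}$ is resolved by the bar double complex with terms
$\Z[L^s]\otimes R_t$. By Lemma~\ref{lem:formal}(ii),
$\hH_t(\Z[L^s]\otimes R_*)=0$ for $t<m$. The spectral sequence of the double
complex thus gives an exact sequence
\[
 \hH_m(\Z[L]\otimes R_*)\longrightarrow M\longrightarrow
 \hH_m(C(\cG)_{hL})\longrightarrow0 .
\]
Elements in the image of the first map are represented by polynomial sums of
cycles $(g-1)z$ with $g\in L$.
\end{proof}

\begin{lemma}\label{lem:idempotent}
Let $L$ be as above and let $M'\le M$ be a submodule. Then
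$\overline{I_L^kM'}=\overline{I_L^2M'}$ for all $k\ge2$.
\end{lemma}
\begin{proof}
It suffices to show that $(g-1)(h-1)z\in\overline{I_L^3M'}$ for $g,h\in L$ and
$z\in M'$. Modulo $I_L^3M'$, this expression is additive in $g$ and in $h$. For
$k\in\PP\cap{}^*\N$ put
\[
 z_k=\bigl(g^{2^k}-1\bigr)\bigl(h^{2^{-k}}-1\bigr)z .
\]
Then $z_k-z_{k+1}\in I_L^3M'$. Summing gives
$z_0-z_k\in\overline{I_L^3M'}$ for all such $k$.

The stabilizer of $z$ in $U$ is $\sigma$-internal and contains $\exp\fu_\ft$.
By (S) it contains $\{u\colon\|\log u\|\le e^{-\omega^r}\}$ for some $r\in\N$.
So $z_k=0$ when $k$ is a sufficiently large power of $\omega$.
\end{proof}

\begin{lemma}[Nakayama lemma]\label{lem:nakayama}
Let $d\ge0$, assume that $\dim M\le d$, and assume that
$\dim(M/\overline{I_WM})\le d-1$ whenever $\dim W\le d$. Then $\dim M\le d-1$.
\end{lemma}
\begin{proof}
For normal subgroups $A,B$ of $U$, the identity
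\[
 (a-1)(b-1)=(b-1)(a-1)+(aba^{-1}b^{-1}-1)ba
\]
shows that $I_AI_B\subseteq I_BI_A+I_{[A,B]}$. If $c\ge1$ bounds the nilpotency
class of $U$, then iteration gives $I_A^cI_B\subseteq I_BI_A$.

For a submodule $M'$ put $E_WM'=\overline{I_W^2M'}$. By
Lemma~\ref{lem:idempotent}, the operator $E_W$ is idempotent and
\begin{equation}\label{eq:commute}
 E_W\bigl(\overline{I_{W'}M'}\bigr)=\overline{I_W^{2c}I_{W'}M'}
 \subseteq\overline{I_{W'}E_WM'} .
\end{equation}
Hence the operators $E_W$ commute, and $E_rM'=\overline{J_rM'}$ defines an
idempotent operator for each $r\ge-1$.

We claim that if $M''$ is a closed submodule with $\dim(M/M'')\le r$, then
$E_rM\subseteq M''$. Let $M_0=\{z\colon J_rz\subseteq M''\}$. If $M_0\ne M$,
then some $z\notin M_0$ satisfies $J_rz\subseteq M_0$. But then
$J_rz\subseteq\overline{J_r^2z}\subseteq M''$ by idempotence, a contradiction.

Put $M_1=E_{d-1}M$. By the claim, $E_dM=0$, and $M_1\subseteq\overline{I_WM}$
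whenever $\dim W\le d$. Apply $E_{d-1}$ to this inclusion and use
\eqref{eq:commute}. This gives $M_1=\overline{I_WM_1}$, and hence
$M_1=E_WM_1$, for all such $W$. Therefore $M_1=E_dM_1=0$. So $J_{d-1}M=0$.
\end{proof}

\begin{proposition}\label{prop:vanishing}
If $m+1<\nu(G)$, then $\hH_m(\cG)=0$.
\end{proposition}
\begin{proof}
By induction we may assume that $\hH_i(\cG)=0$ for $i<m$.
Corollary~\ref{cor:support} and Lemma~\ref{lem:transfer}(ii) show that
$\dim M\le m$. It remains to prove, for $0\le d\le m$, that $\dim M\le d$
implies $\dim M\le d-1$.

Let $\dim W\le d$ and put $\fl=\fl_W$. The weights of $\bar\fu=\fu/\fl$ lie in
$W$, so $\bar\fu$ is tame by Lemma~\ref{lem:weights}(i). Form the complex $K$
with $n=m+1$. By \eqref{eq:K}, for $i\le m+1$ the module $H_i(\bar\cF_K)$ has a
finite filtration whose factors are subquotients of
\[
 H_a(\bar\cF_{H_b(\fl)}),\qquad a+b=i,\quad b\ge1 .
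\]
If $a\ge d$, then $b+d\le m+1<\nu$. In this case the term vanishes, by
Lemma~\ref{lem:weights}(ii) and Corollary~\ref{cor:support}. If $a<d$, it has
dimension at most $d-1$ by the same corollary. Lemma~\ref{lem:transfer}(ii) now
gives $\dim\hH_{m+1}(\bar\cF_K)\le d-1$. By Proposition~\ref{prop:linear} and
Lemma~\ref{lem:hurewicz}, $M/\overline{I_WM}$ is a quotient of this module. So
Lemma~\ref{lem:nakayama} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $2\le m+1<\nu$, and suppose that $\FV^{m+1}$ is not polynomially bounded.
Every $m$-cycle is a sum of cycles with disjoint connected supports. So for each
$k\in\N$ there is an $m$-cycle $z_k$ in $X$ with connected support and no
filling of norm at most $(\|z_k\|+k)^k$. Let $\omega$ be the class of the
sequence $(\|z_k\|+k)_k$, let $z$ be the internal cycle given by $(z_k)_k$, and
let $o$ be a vertex of $z$. Then $z$ lies in $\Z\langle X_m\rangle$ and is not a
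boundary there. This contradicts Propositions~\ref{prop:model}
and~\ref{prop:vanishing}.
\end{proof}

\section{The critical dimension}\label{sec:lower}

To obtain an exponential lower bound we compare the scale $\omega$ with the
larger scale $\omega'=\lceil e^{\sqrt\omega}\rceil$. In this section a prime
marks objects defined using $\omega'$. The inclusions $\PP\subset\PP'$,
$\EE\subset\EE'$, and $\Z\langle S\rangle\subseteq\Z\langle S\rangle'$ map each
of our complexes and homology groups to its primed version. These maps commute
with the chain maps used in Propositions~\ref{prop:model}
and~\ref{prop:linear} and in Lemma~\ref{lem:hurewicz}.

\begin{proposition}\label{prop:survive}
If $\nu=\nu(G)<\infty$, then the map $\hH_{\nu-1}(\cG)\to\hH'_{\nu-1}(\cG')$ is
non-zero.
\end{proposition}
\begin{proof}
Choose a relation \eqref{eq:relation} with $b+j=\nu$. By minimality and
Carath\'eodory's theorem, $\alpha_1,\dots,\alpha_j$ are linearly independent.
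So $\fu$ has a tame abelian quotient
$\bar\fu=\fu/\fl=\R(\alpha_1)\oplus\dots\oplus\R(\alpha_j)$. Form $K$ with
$n=\nu$, and put $\cE=\bar\cF_{\R(\lambda)}$. Thus
\[
 \cE(\sigma)=\Z[\bar U/\bar U_\sigma]\otimes\EE/\PP_{\lambda,\sigma}.
\]

\emph{Step 1: a map with small cokernel.} Choose a graded cocycle
$\Lambda^b\fu\to\R(\lambda)$ that is non-zero on $H_b(\fu)$. Together with the
augmentation of $\cU(\bar\fu)$, it defines a chain map of $\bar\fu$-modules from
$K$ to $\R(\lambda)$, placed in degree $b$. By Lemma~\ref{lem:weights}(iii)
this map is surjective on $H_b$. Its kernel $K^\circ$ therefore satisfies
$H_q(K^\circ)=H_q(K)$ for $q<b$. The cokernel of the induced map
\[
 \theta\colon H_\nu(\bar\cF_K)\longrightarrow H_j(\cE)
\]
embeds in $H_{\nu-1}(\bar\cF_{K^\circ})$. This module is built from subquotients
of the $H_a(\bar\cF_{H_q(K^\circ)})$ with $a+q=\nu-1$. The terms with $q<b$
vanish, by \eqref{eq:K}, Lemma~\ref{lem:weights}(ii), and
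Corollary~\ref{cor:support}. The others have $a\le j-1$. Hence
$\dim\operatorname{coker}\theta\le j-1$.

\emph{Step 2: a cycle.} Let $u_1,\dots,u_j$ be the standard basis vectors of
$\bar U=\EE^j$, and put $\xi=\prod_k(u_k-1)\in\Z\bar U$. Let $x_0=0$. For
$1\le k\le j$ choose $x_k\in V_\PP$ with $\alpha_k(x_k)=-\omega/t_k$ and
$\alpha_l(x_k)=0$ for $l\ne k$. Then $\lambda(x_k)=\omega$. On the simplex
$\sigma=(x_0,\dots,x_j)$ consider the element
\[
 z=\xi\otimes e^\omega\in\cE(\sigma).
\]
It vanishes on the face opposite $x_0$, where $\lambda=\omega$. For $k\ge1$ it
vanishes on the face $\tau$ opposite $x_k$, because $u_k\in\bar U_\tau$. So $z$
is a cycle.

A subspace $W$ with $\dim W<j$ omits some $\alpha_k$, so $\xi\in\bar I_W$. A
power of $\xi$ therefore lies in $\bar J_{j-1}$. By Step~1 and
Lemma~\ref{lem:transfer}(i), the class of $\xi^sz$ lies in the image of $\theta$
for some $s\in\N$. By Proposition~\ref{prop:vanishing},
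Lemma~\ref{lem:hurewicz}, and Proposition~\ref{prop:linear}, the map
$\hH_{\nu-1}(\cG)\to\hH_\nu(\bar\cF_K)$ is surjective. So some class in
$\hH_{\nu-1}(\cG)$ maps to $[\xi^sz]\in\hH_j(\cE)$. It suffices to show that
$[\xi^sz]$ has non-zero image in $\hH'_j(\cE')$.

\emph{Step 3: detecting the cycle.} Put $\alpha_0=\lambda$ and let $y$ be the
barycentre of $\sigma$. Colour each $x\in V_{\PP'}$ by the least
$k\in\{0,\dots,j\}$ with $\alpha_k(x)\le\alpha_k(y)$. Such a $k$ exists by
\eqref{eq:relation}. If a simplex $\tau$ carries all colours, then
$\PP'_{\alpha_k,\tau}\subseteq\PP'_{\alpha_k,y}$ for all $k$. So there is a
natural projection $\cE'(\tau)\to\cE'(y)$.

Define $\rho\colon C_j(\cE')\to\cE'(y)$ as follows. On a simplex carrying all
colours, it is this projection times the sign of the permutation of the
colours. On other simplices it is zero. The map $\rho$ is definable. It
vanishes on boundaries, since a $(j+1)$-simplex has either no fully coloured
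face or two whose contributions cancel. The vertex $x_k$ has colour $k$, so
$\rho(\xi^sz)=\xi^{s+1}\otimes e^\omega$. We show that this element is non-zero
in $\hH'_0(\cE'(y))$.

The group $\cE'(y)$ has generators $(u,r)\in\bar U'\times\EE'$. Its relations
are additivity in $r$, the relations $(u,r)=0$ for $r\in\PP'_{\lambda,y}$, and
the relations $(u,r)=(ua,r)$ for $a\in\bar U'_y$. Suppose that
$\xi^{s+1}\otimes e^\omega$ is an internal combination of relations with norm in
$\PP'$. Join $u$ to $ua$ whenever this pair occurs in one of the relations used.
Let $A$ be the internal connected component of the identity in the resulting
graph. The group $\bar U'_y=\prod_ke^{\alpha_k(y)}\PP'$ is closed under internal
sums with a number of terms in $\PP'$, so $A\subseteq\bar U'_y$.

We have $\alpha_k(y)=-\omega/((j+1)t_k)$ for $k\ge1$, while $\log\omega'$ is
approximately $\sqrt\omega$. So $\bar U'_y$ consists of infinitesimal vectors,
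and the identity is the only point of $A$ in the support of $\xi^{s+1}$. Its
coefficient is $\pm1$. Apply the internal linear map that sends $(u,r)$ to $r$
if $u\in A$ and to $0$ otherwise. We obtain $e^\omega\in e^{\lambda(y)}\PP'$.
Since $\lambda(y)=j\omega/(j+1)$, this says that $e^{\omega/(j+1)}\in\PP'$,
which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By Propositions~\ref{prop:model} and~\ref{prop:survive}, some cycle in
$\Z\langle X_{\nu-1}\rangle$ is not a boundary in $\Z\langle X'_*\rangle'$. It
has no filling in ${}^*X$ of norm at most $\omega'$, because the components of
such a filling that meet the cycle would form a filling in
$\Z\langle X'_\nu\rangle'$. Thus for every infinite $\omega$ there is a $k\in\N$
with ${}^*\FV^\nu(\omega^k)>e^{\sqrt\omega}$.

It follows that there is a $k\in\N$ with $\FV^\nu(w^k)>e^{\sqrt w}$ for all
integers $w\ge k$. Otherwise choose a counterexample $w_k$ for each $k$, and
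take $\omega$ to be the class of $(w_k)_k$. This proves the lower bound.

For the upper bound use the coordinates $(Z,x)\mapsto\exp(Z)a(x)$ from
$\fn\times V$ to $G$. By \eqref{eq:ad} and the Baker--Campbell--Hausdorff
formula, the ball of radius $r\ge1$ about $1$ lies in a convex set
$\{\|Z\|\le e^{Cr},\ \|x\|\le Cr\}$. On this set the Euclidean and
left-invariant metrics are $e^{C'r}$-bi-Lipschitz. A simplicial cycle of norm
$v$ with connected support has diameter $O(v)$. After a translation, its
Euclidean cone therefore has volume at most $e^{C''v}$.
\end{proof}

\section{Consequences and sharpness}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
A connected Lie group is quasi-isometric to a simply connected solvable Lie
group $G$; see \cite[Section~1.3]{CT}. A virtually polycyclic group has a
finite-index subgroup that is a cocompact lattice in such a group
\cite[Chapter~IV]{Raghunathan}. So the first assertion follows from
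Theorem~\ref{thm:main}.

In the polycyclic case $G$ is unimodular, so the top homology of $\fu$ has
weight zero. Hence $\nu(G)\le\dim\fu$ if $\fu\ne0$, while $\nu(G)=\infty$ if
$\fu=0$. Finally, $\fu=0$ if and only if $G$ has polynomial
growth~\cite{GuivarchGrowth}, that is, if and only if $\Gamma$ is virtually
nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibre}]
Let $\fu_i$ be the exponential radical of $G_i$. It lies in the Lie algebra of
$N_i$, because $Q$ is nilpotent. So $\fu_1\times\fu_2$ is an ideal in the Lie
algebra of $P$, and the quotient has purely imaginary adjoint spectrum. Since
$P$ surjects to both $G_i$, it has no zero weight on $H_1(\fu_1\times\fu_2)$.
Hence $\fu_1\times\fu_2$ is the exponential radical of $P$.

By the K\"unneth formula, a relation of length $n$ for $P$ can be written as
$\chi_1+\chi_2=0$. Here $\chi_i$ is a character of $G_i$. Up to a positive
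factor it is either an empty sum, in which case we put $n_i=0$, or an
expression as in \eqref{eq:relation} of some length $n_i\ge1$. Moreover
$n_1+n_2=n$.

If $n_2=0$, then $\chi_1=0$ and $n\ge\nu(G_1)$. The case $n_1=0$ is symmetric.
Otherwise each $\chi_i$ vanishes on $N_i$, since $N_1\times N_2\subseteq P$. If
$N_i$ has exponential radical $\fu_i$, this is a relation for $N_i$. So
$n_i\ge k_i+1$ in either case, and $n\ge k_1+k_2+2$. Now apply
Theorem~\ref{thm:main}.
\end{proof}

For many groups only the relations with $b=1$ matter. The following class
contains the groups that act simply transitively on the regular horospheres of
a symmetric space.

\begin{corollary}\label{cor:iwasawa}
Let $KAN$ be an Iwasawa decomposition of a real semisimple Lie group, and let
$A'\le A$ be a connected subgroup on which no simple restricted root vanishes.
Then $\ell(A'N)+1$ is the least number of simple restricted roots whose
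restrictions to $A'$ contain $0$ in their convex hull. If there is no such set
of roots, then $\ell(A'N)=\infty$.
\end{corollary}
\begin{proof}
The exponential radical is the Lie algebra of $N$, and $\Phi_1$ consists of the
restrictions of the simple restricted roots. By Kostant's
theorem~\cite{Kostant}, each element of $\Phi_b$ is the restriction of
$\rho-w\rho$. Here $w$ is an element of length $b$ in the complex Weyl group and
$\rho$ is half the sum of the positive roots. This weight involves only the
simple roots occurring in a reduced word for $w$, and it is a sum of $b$ roots
of $N$. It is therefore a positive combination of at least one and at most $b$
elements of $\Phi_1$. So a shortest relation can be chosen with $b=1$.
\end{proof}

For example, consider the real analogue of the groups of Abels and
Brown~\cite{AbelsBrown}: the upper triangular $d\times d$ matrices, $d\ge3$, with
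positive diagonal and with both corner entries of the diagonal equal to $1$. Its
filling functions are polynomially bounded in dimensions at most $d-2$, and
$\FV^{d-1}$ grows at least like $\exp(v^c)$.

Theorem~\ref{thm:fibre} is sharp. Let $G_i$ be the product of $k_i+1$ copies of
the $ax+b$ group. Map it to $\R$ by the sum of its weights, with opposite signs
for $i=1$ and $i=2$. Then $\ell(G_i)=\infty$, and the kernels give the numbers
$k_i$ of the theorem. The $k_1+k_2+2$ weights of $P$ satisfy a single linear
relation, namely that their sum is zero. So $\ell(P)=k_1+k_2+1$.

Finally, the mixed relations cannot be omitted from the definition of $\nu$.

\begin{proposition}\label{prop:mixed}
There is a simply connected solvable Lie group $G$ of dimension nine such that
$0\notin\Phi_b$ for all $b\ge1$ and no three elements of $\Phi_1$ contain $0$ in
their convex hull, but $\FV^3_G$ grows at least like $\exp(v^c)$ for some $c>0$.
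\end{proposition}
\begin{proof}
Let $\beta_1,\beta_2,\beta_3$ be a basis of $V^*$, where $V=\R^3$, and put
$\lambda=\beta_1+\beta_2+\beta_3$ and $\alpha=-\sqrt2\,\lambda$. Grade the
strictly upper triangular $4\times4$ matrices by giving $e_{i,i+1}$ the weight
$\beta_i$, and let $\mathfrak v$ be their quotient by the centre. Put
$\fu=\mathfrak v\times\R(\alpha)$ and $G=\exp\fu\rtimes V$, where $V$ acts
according to the grading.

The set $\Phi_1=\{\beta_1,\beta_2,\beta_3,\alpha\}$ has the property that any
three of its elements are linearly independent. As $\sqrt2$ is irrational, no
non-empty sum of weights of $\fu$ is zero. So $0\notin\Phi_b$ for all $b\ge1$,
and $\nu(G)\ge3$. The central extension defining $\mathfrak v$ does not split,
so $\lambda\in\Phi_2$. Thus $\lambda+\alpha/\sqrt2=0$ is a relation of length
three. Hence $\nu(G)=3$, and Theorem~\ref{thm:main}(ii) applies.
\end{proof}

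\begin{thebibliography}{99}\small

\bibitem{Abels} H.~Abels, \emph{Finite presentability of $S$-arithmetic groups.
Compact presentability of solvable groups}, Lecture Notes in Math.\ 1261,
Springer, 1987.

\bibitem{AbelsBrown} H.~Abels and K.~S.~Brown, Finiteness properties of solvable
$S$-arithmetic groups: an example, \emph{J. Pure Appl. Algebra} 44 (1987).

\bibitem{Aberg} H.~\AA berg, Bieri--Strebel valuations (of finite rank),
\emph{Proc. London Math. Soc.} 52 (1986).

\bibitem{ABDY} A.~Abrams, N.~Brady, P.~Dani, and R.~Young, Homological and
homotopical Dehn functions are different, \emph{Proc. Natl. Acad. Sci. USA} 110
(2013).

\bibitem{CS} T.~Cohen and M.~Shusterman, Virtual surjection and the
$n$-$(n+1)$-$(n+2)$ theorem for discrete groups, arXiv:2607.18079.

\bibitem{CT} Y.~Cornulier and R.~Tessera, Geometric presentations of Lie groups
and their Dehn functions, \emph{Publ. Math. IH\'ES} 125 (2017).

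\bibitem{Drutu} C.~Dru\c tu, Filling in solvable groups and in lattices in
semisimple groups, \emph{Topology} 43 (2004).

\bibitem{ECHLPT} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson, and
W.~Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{Gromov} M.~Gromov, \emph{Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser.\ 182, Cambridge Univ. Press, 1993.

\bibitem{GuivarchGrowth} Y.~Guivarc'h, Croissance polynomiale et p\'eriodes des
fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973).

\bibitem{Guivarch} Y.~Guivarc'h, Sur la loi des grands nombres et le rayon
spectral d'une marche al\'eatoire, \emph{Ast\'erisque} 74 (1980).

\bibitem{HMR} P.~Hilton, G.~Mislin, and J.~Roitberg, \emph{Localization of
nilpotent groups and spaces}, North-Holland, 1975.

\bibitem{JR} R.~Ji and B.~Ramsey, The isocohomological property, higher Dehn
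functions, and relatively hyperbolic groups, \emph{Adv. Math.} 222 (2009).

\bibitem{Kostant} B.~Kostant, Lie algebra cohomology and the generalized
Borel--Weil theorem, \emph{Ann. of Math.} 74 (1961).

\bibitem{Kuckuck} B.~Kuckuck, Finiteness properties of fibre products over
virtually nilpotent quotients, arXiv:2609.08911.

\bibitem{LP} E.~Leuzinger and C.~Pittet, On quadratic Dehn functions,
\emph{Math. Z.} 248 (2004).

\bibitem{LY} E.~Leuzinger and R.~Young, The distortion dimension of
$\mathbb Q$-rank $1$ lattices, \emph{Geom. Dedicata} 187 (2017).

\bibitem{Nomizu} K.~Nomizu, On the cohomology of compact homogeneous spaces of
nilpotent Lie groups, \emph{Ann. of Math.} 59 (1954).

\bibitem{Osin} D.~Osin, Exponential radicals of solvable Lie groups,
\emph{J. Algebra} 248 (2002).

\bibitem{Pallier} G.~Pallier, Nilpotent groups have polynomially bounded
homological filling invariants, arXiv:2603.25890.

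\bibitem{Raghunathan} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie
groups}, Springer, 1972.

\bibitem{SW} R.~Sauer and J.~Weis, Polynomial homological Dehn functions from
non-proper actions, arXiv:2606.25897.

\bibitem{Scholze} P.~Scholze, \emph{Lectures on condensed mathematics} (joint
work with D.~Clausen), lecture notes, Bonn, 2019.

\bibitem{SuslinWodzicki} A.~Suslin and M.~Wodzicki, Excision in algebraic
$K$-theory, \emph{Ann. of Math.} 136 (1992).

\bibitem{Young} R.~Young, Lipschitz connectivity and filling invariants in
solvable groups and buildings, \emph{Geom. Topol.} 18 (2014).

\end{thebibliography}

\end{document}
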